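\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\C}{\mathbb{C}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Rc}{\check R}
\newcommand{\hl}{\widehat\lambda}
\newcommand{\sn}{\mathfrak{S}_n}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\begin{document}

\title[Transition probabilities of the open ASEP]{Formulae for the transition
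probabilities of the asymmetric exclusion process with open boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Staircase tableaux and Askey-Wilson moments describe the asymmetric exclusion
process with open boundaries after infinite time. We give a formula which holds
at every time, with all five parameters general. On $n$ sites, each transition
probability, jointly with the current, is an $n$-fold contour integral. Its
denominator is a product of $n$ explicit quadratic polynomials, and its numerator
contains two sums over subsets of the staircase shape. We obtain from it all left
and right eigenvectors and their norms. The residue at the origin is the
staircase tableaux formula for the steady state, and the Jacobian of the
quadratic polynomials at the origin is the partition function. We also give a
determinantal formula for the current at finite time, which is symmetric in the
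four Askey-Wilson parameters.

\medskip\noindent
[Keywords: asymmetric exclusion process, transition probabilities, staircase
tableaux, Askey-Wilson polynomials, multidimensional residues]
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro}

Corteel and Williams \cite{CW} expressed the steady state of the asymmetric
exclusion process (ASEP) with open boundaries as a sum over staircase tableaux.
Corteel, Stanley, Stanton and Williams \cite{CSSW} then found explicit formulae
for the partition function and for the Askey-Wilson moments which govern it.
These results, like the Matrix Ansatz \cite{DEHP,USW} behind them, concern one
eigenvector of a $2^n\times 2^n$ matrix. Here we find the others, and assemble
them into a formula for the law of the process at any time, from any initial
state.

\begin{definition}\label{asep}
The \emph{ASEP} on $n\geq1$ sites is the continuous time Markov chain $\eta_t$ on
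$\{\circ,\bullet\}^n$ in which a factor $\bullet\circ$ becomes $\circ\bullet$ at
rate $1$, and $\circ\bullet$ becomes $\bullet\circ$ at rate $q$. Particles enter
and leave the first site at rates $\alpha$ and $\gamma$. They leave and enter the
last site at rates $\beta$ and $\delta$. The \emph{current} $J_t$ is the number of
exits minus the number of entries at the last site up to time $t$.
\end{definition}

Give $\C^2$ the ordered basis $\circ,\bullet$. For $1\le i<n$ let $m_i$ act on
the factors $i,i+1$ of $(\C^2)^{\otimes n}$ by
\[
m_i\ket{\bullet\circ}=\ket{\circ\bullet}-\ket{\bullet\circ},\qquad
m_i\ket{\circ\bullet}=q\ket{\bullet\circ}-q\ket{\circ\bullet},\qquad
m_i\ket{\circ\circ}=m_i\ket{\bullet\bullet}=0.
\]
For $\omega\neq0$ let
\[
m_0=\begin{pmatrix}-\alpha&\gamma\\ \alpha&-\gamma\end{pmatrix},\qquad
m_n=\begin{pmatrix}-\delta&\beta\omega\\ \delta/\omega&-\beta\end{pmatrix}
\]
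act on the first and last factors, and put $M=m_0+m_1+\dots+m_n$. Then
\[
\bra{\tau}e^{tM}\ket{\sigma}=\mathbb{E}_\sigma\bigl[\omega^{J_t};\ \eta_t=\tau\bigr].
\]
At $\omega=1$ this is the transition probability from $\sigma$ to $\tau$, and
$1+M/(n+1)$ is the discrete time chain of \cite{CSSW}.

Let $Z_\sigma$ be the generating polynomial of staircase tableaux of type
$\sigma$, and let $Z_n$ be the sum of the $Z_\sigma$ over words of length $n$. We
need only the following two facts about them; see also \cite[Sections 1 and
4.3]{CSSW}.

\begin{theorem}\cite[Corteel, Williams]{CW}\label{CWthm}
The steady state probability of $\sigma$ is $Z_\sigma/Z_n$. For every word
$\sigma$ of length $k$,
\[
\beta Z_{\sigma\bullet}-\delta Z_{\sigma\circ}=(\alpha\beta-\gamma\delta q^k)Z_\sigma .
\]
\end{theorem}

Contour integrals for transition probabilities are known on other lattices. They
are due to Sch\"utz \cite{Sch} and Tracy and Widom \cite{TW} on $\mathbb Z$, and
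to Liu, Saenz and Wang \cite{LSW} on a ring. For a half-line with one open
boundary, Garbali, de Gier, Mead and Wheeler \cite{GGMW} treat the empty initial
state. The recent paper \cite{GGGMW} treats initial and final states with equally
many particles.

With two open boundaries, de Gier and Essler \cite{dGE} found Bethe equations for
the eigenvalues. Eigenvectors have been constructed by the coordinate Bethe
ansatz \cite{CRS}, and, for a chain with generic inhomogeneities, by separation of
variables \cite{Nic,KMN}. See also \cite{LP,Wen}. We know of no earlier formula
for the transition probabilities.

We now define the ingredients of our formula. Assume $q\neq1$, and set
\[
g_L(y)=(1-q)y+(1-y)(\alpha+\gamma y),\qquad
g_R(y)=(1-q)y+(1-y)(\beta+\delta y).
\]
In terms of the Askey-Wilson parameters $a,b,c,d$ of \cite{CSSW}, their product is
\[
g(y)=g_L(y)g_R(y)=\alpha\beta(1+ay)(1+by)(1+cy)(1+dy).
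\]
We also use the variables
\[
v(y)=\frac{(1-y)(1-qy)}{(1-q)^2y},\qquad X=\frac{(1-y)(1-y^{-1})}{(1-q)^2}.
\]

\begin{definition}\label{quadrics}
Let $\lambda=(\lambda_0,\dots,\lambda_{n-1})$ be unknowns, and let $\lambda_n$ be
the constant $(\omega-1)(\alpha\beta-\gamma\delta q^{n-1}/\omega)$. Put
\begin{equation}\label{Lambda}
\Lambda(y)=1+\frac{(1-y^2)(1-qy^2)}{g(y)}\,
\frac{(1-q)^{2n}y^n}{(1-qy)^{2n}}\,\sum_{k=0}^n\lambda_k\,v(y)^k .
\end{equation}
The quadratic polynomials $P_k(\lambda)$ are defined by the expansion at $y=1$
\begin{equation}\label{Pdef}
(1-q)^2\,\frac{\Lambda(y)\Lambda(1/y)-1}{(1-y^2)(1-y^{-2})}
=\sum_{k\geq0}P_k(\lambda)X^k .
\end{equation}
We write $J(\lambda)=\det(\partial P_k/\partial\lambda_l)_{0\le k,l<n}$ and
$u(y)=(1+\Lambda(y))/2$.
\end{definition}

Let $s_0$ invert the first coordinate of $\by=(y_1,\dots,y_n)$, and let $s_i$
exchange $y_i$ and $y_{i+1}$. Put $\theta_0=y_1^2$ and $\theta_i=y_{i+1}/y_i$. The
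operators
\[
A_iF=\frac{F-\theta_i\,F\circ s_i}{1-\theta_i}\quad(i\geq0),\qquad
B_0F=\frac{F\circ s_0}{g_L(1/y_1)},\qquad
B_iF=\frac{F\circ s_i}{1-q/\theta_i}\quad(i\geq1)
\]
act on functions which are holomorphic near $\one=(1,\dots,1)$.

\begin{definition}\label{RL}
Label the boxes in each row of the staircase shape $(n,n-1,\dots,1)$ by
$0,1,2,\dots$ from left to right. Order the boxes row by row, starting from the
top. Let $T$ be a set of boxes and $\varphi$ a function of one variable. Begin
with
\[
\prod_{j=1}^n\varphi(y_j)\prod_{i<j}(1-qy_iy_j)
\]
and go through the boxes in order. At a box labeled $i$, apply $B_i$ if the box is
in $T$ and $A_i$ if it is not. The value of the result at $\one$ is the
\emph{weight} $\wt_T(\varphi)$.

If the boxes of $T$ have labels $i_1,\dots,i_p$, in order, let
$m_T=m_{i_p}\cdots m_{i_1}$ and $m_T'=m_{i_1}\cdots m_{i_p}$. With
\[
\bra{\ell}=(-\delta/\omega,\ \beta)^{\otimes n},\qquad
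\ket{r}=\bigotimes_{x=1}^n\binom{\beta}{\delta q^{n-x}/\omega},
\]
we define a column vector and a row vector by
\[
R(\lambda)=\sum_T\wt_T\Bigl(\frac{g(y)u(y)}{(1-q)y}\Bigr)\,m_T\ket{r},\qquad
L(\lambda)=\sum_T\wt_T\bigl(g_L(y)u(y)\bigr)\,\bra{\ell}m_T' .
\]
Their entries $R_\tau$ and $L_\sigma$ are polynomials in $\lambda$. Finally, let
\[
c_n=\prod_{i=0}^{n-1}(\beta+\delta q^i/\omega)(\alpha\beta-\gamma\delta q^i/\omega).
\]
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Suppose that $q\neq1$ and $c_n\neq0$. For all states $\sigma,\tau$ and all
$t\geq0$,
\begin{equation}\label{mainformula}
\mathbb{E}_\sigma\bigl[\omega^{J_t};\ \eta_t=\tau\bigr]
=\frac{1}{c_n}\oint\cdots\oint
\frac{e^{t\lambda_0}\,R_\tau(\lambda)\,L_\sigma(\lambda)}
{P_0(\lambda)P_1(\lambda)\cdots P_{n-1}(\lambda)}
\prod_{k=0}^{n-1}\frac{d\lambda_k}{2\pi i}.
\end{equation}
The contours are the circles $|\lambda_k|=\varrho^{2-2^{-k}}$, for any
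sufficiently large $\varrho$. More generally, for complex parameters and any
entire function $F$, replacing $e^{t\lambda_0}$ by $F(\lambda_0)$ gives
$\bra{\tau}F(M)\ket{\sigma}$.
\end{theorem}

The theorem does not require $M$ to be diagonalizable. For $\beta>0$,
$\delta\geq0$ and $\omega=1$, the constant $c_n$ vanishes only when
$\alpha\beta=\gamma\delta q^i$ for some $i<n$. These are the familiar singular
parameters of the Matrix Ansatz. There, and at $q=1$, the formula must be read as
a limit.

\begin{corollary}\label{spectrum}
Under the same assumptions, the equations $P_0=\dots=P_{n-1}=0$ have $2^n$
solutions, counted with multiplicity, and their coordinates $\lambda_0$ are the
eigenvalues of $M$. At each solution, $R(\lambda)$ and $L(\lambda)$ are nonzero
right and left eigenvectors, and
\[
L(\lambda)R(\lambda)=c_nJ(\lambda).
\]
The $R_\tau$ form a basis of $\C[\lambda]/(P_0,\dots,P_{n-1})$, and in this basis
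multiplication by $\lambda_0$ is given by $M$.
\end{corollary}

When $\omega=1$ the origin is a solution, and it accounts for the staircase
tableaux. To state this we introduce the determinant
\begin{equation}\label{Ddef}
D(\lambda)=\det_{0\le k,l<n}\Biggl([X^k]\sum_{z\in\{y,1/y\}}
\frac{g(z)\,u(z)\,(-v(z))^l}{(1-q)\,z\,(1-z^2)}\Biggr).
\end{equation}

\begin{corollary}\label{stationary}
Let $\omega=1$. Then
\[
Z_\tau=\frac{R_\tau(0)}{\prod_{i=0}^{n-1}(\beta+\delta q^i)},\qquad
Z_n=J(0)=D(0),
\]
and the residue of \eqref{mainformula} at $\lambda=0$ is $Z_\tau/Z_n$.
\end{corollary}

The same determinant describes the current at finite time.

\begin{corollary}\label{current}
Let $\beta,\omega>0$ and $q\neq1$. Start the ASEP from the product measure in
which site $x$ is occupied with odds $\delta q^{n-x}/(\beta\omega)$. Then
\[
\mathbb{E}\bigl[\omega^{J_t}\bigr]
=\oint\cdots\oint\frac{e^{t\lambda_0}D(\lambda)}{P_0(\lambda)\cdots P_{n-1}(\lambda)}
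\prod_{k=0}^{n-1}\frac{d\lambda_k}{2\pi i}.
\]
The right side depends on the boundary rates only through $g$, so it is symmetric
in $a,b,c,d$. In particular, when $\delta=0$ the law of $J_t$ from the empty
lattice depends on $\alpha,\beta,\gamma$ only through $g$.
\end{corollary}

The proof of Theorem \ref{main} deforms the chain by parameters $y_1,\dots,y_n$
and lets them tend to $1$ at the end. Several of its ideas come from earlier work.
We use Sklyanin's transfer matrix \cite{Skl}. The description of the deformed
spectrum by quadratic equations is that of \cite{Nic,KMN,CYSW}, and determinants
for scalar products in that setting appear in \cite{KMNT}. The use of transfer
matrices to generate a basis is due to Maillet and Niccoli \cite{MN}. Divided
differences were applied to the steady state in \cite{Can,CMW}. What we add is a
pair of dual bases which is explicit in terms of particle configurations and in
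which the limit can be taken, together with the identity that turns the spectral
sum into a single residue. Our formulae are exact, but they are not manifestly
positive, and we do not derive large $n$ asymptotics from them.

In Section \ref{sec:spec} we obtain the quadratic equations. In Section
\ref{sec:vec} we compute the eigenvectors and their norms. In Section
\ref{sec:int} we prove Theorem \ref{main} and Corollary \ref{spectrum}. Section
\ref{sec:special} treats the steady state, the current, and small examples. The
last section collects some open problems.

\section{Quadratic equations for the spectrum}\label{sec:spec}

In this section and the next, the parameters are complex and generic unless we say
otherwise. Let
\[
\Rc_i(y)=1+\frac{1-y}{1-qy}\,m_i,\qquad
K_L(y)=1+\frac{1-y^2}{g_L(y)}\,m_0,\qquad
K_R(y)=1+\frac{1-y^2}{g_R(y)}\,m_n .
\]
Let $s_n$ invert $y_n$. We attach a matrix to each elementary move of $\by$:
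\[
\by\to s_0\by:\ K_L(1/y_1),\qquad
\by\to s_i\by:\ \Rc_i(y_i/y_{i+1}),\qquad
\by\to s_n\by:\ K_R(y_n).
\]
The matrices $1+m_0/\alpha$, $1+m_i$ and $1+m_n/\beta$ satisfy the relations of
the affine Hecke algebra of type $\widetilde C_n$, and the matrices above are their
Baxterizations. We recall the standard consequence, which combines unitarity, the
Yang-Baxter equation and the reflection equations.

\begin{proposition}\cite{Che,SV}\label{cocycle}
The product of the matrices along a sequence of moves depends only on the starting
point and on the element of the affine Weyl group of type $\widetilde C_n$ which
the sequence represents.
\end{proposition}

Let $W=\langle s_0,\dots,s_{n-1}\rangle$ be the group of signed permutations. For
$\bz\in W\by$, write $\Rc(\bz\leftarrow\by)$ for the product along any sequence of
moves $s_0,\dots,s_{n-1}$ from $\by$ to $\bz$. Choose $\bz\in W\by$ with
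$z_n=y_j$, and define
\begin{equation}\label{Sj}
S_j=\Rc(\by\leftarrow s_n\bz)\,K_R(z_n)\,\Rc(\bz\leftarrow\by).
\end{equation}
This sequence of moves represents a translation, which does not depend on the
choice of $\bz$. Hence the $S_j$ are well defined and commute. Choosing
$z_n=1/y_j$ instead gives $S_j^{-1}$.

From now on $\Lambda$ denotes the function \eqref{Lambda} with $(1-qy)^{2n}$
replaced by
\[
\Pi(y)=\prod_{j=1}^n(1-qy/y_j)(1-qyy_j).
\]
At $\by=\one$ this is the original function. We write $\Lambda(y;\lambda)$ when we
wish to display $\lambda$.

\begin{proposition}\label{transfer}
There are matrices $\hl=(\hl_0,\dots,\hl_{n-1})$, holomorphic in $\by$ near
$\one$, such that $S_j^{\pm1}=\Lambda(y_j^{\pm1};\hl)$ for all $j$, and such that
$\hl_0=M$ at $\by=\one$.
\end{proposition}

\begin{proof}
Adjoin a copy of $\C^2$ labeled $*$. Let $\mathsf R_{*j}(y)$ be $\Rc(y)$ acting on
the ordered pair of factors $(*,j)$, followed by their exchange, and define
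$\mathsf R_{j*}(y)$ likewise. Let $E_\circ,E_\bullet$ be the two projections at
site $j$, and let $E_+=\ket{\bullet}\bra{\circ}$ and
$E_-=\ket{\circ}\bra{\bullet}$. As matrices in the space $*$,
\begin{align*}
(1-qy)\mathsf R_{*j}(y)&=\begin{pmatrix}(1-qy)E_\circ+q(1-y)E_\bullet&(1-q)yE_+\\
(1-q)E_-&(1-y)E_\circ+(1-qy)E_\bullet\end{pmatrix},\\
(1-qy)\mathsf R_{j*}(y)&=\begin{pmatrix}(1-qy)E_\circ+(1-y)E_\bullet&(1-q)E_+\\
(1-q)yE_-&q(1-y)E_\circ+(1-qy)E_\bullet\end{pmatrix}.
\end{align*}
With $K_L$ acting on $*$, put
\[
U(y)=\mathsf R_{*n}(y/y_n)\cdots\mathsf R_{*1}(y/y_1)\,K_L(y)\,
\mathsf R_{1*}(yy_1)\cdots\mathsf R_{n*}(yy_n).
\]
Let $\kappa_L=1-q-\alpha+\gamma$ and $\kappa_R=1-q-\beta+\delta$. The transfer
matrix is $\mathcal T(y)=\tr_*(\widetilde K(y)U(y))$, where
\[
\widetilde K(y)=\frac{1-qy^2}{g_R(y)}
\begin{pmatrix}\dfrac{\beta-\delta+q\kappa_Ry}{1-q^2y^2}&\beta\omega\\[3mm]
\dfrac{\delta}{q\omega}&\dfrac{\kappa_Ry+q(\beta-\delta)y^2}{1-q^2y^2}\end{pmatrix}.
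\]
A computation with $2\times2$ matrices gives
\begin{equation}\label{Ktilde}
\tr_*\bigl(\widetilde K(y)\,\Rc_{n*}(y^2)\bigr)=K_R(y),
\end{equation}
where $\Rc_{n*}$ acts on the pair $(n,*)$.

\emph{Special values.} At $y=\pm1$ we have $K_L=1$, the factors of $U$ cancel in
pairs, and $\tr\widetilde K=1$ by \eqref{Ktilde}. So $\mathcal T(\pm1)=1$. At
$y=y_n^{\pm1}$ one of the outer factors of $U$ is the exchange of $*$ and $n$, and
\eqref{Ktilde} gives $\mathcal T(y_n^{\pm1})=S_n^{\pm1}$. By the Yang-Baxter
equation, $\Rc_i(y_i/y_{i+1})$ conjugates $\mathcal T(y)$ to the transfer matrix
for $s_i\by$. Therefore $\mathcal T(y_j^{\pm1})=S_j^{\pm1}$ for all $j$.

Suppose now that $\by=\one$, and regard $*$ as site $n+1$. To first order in
$1-y$,
\[
U(y)=\Rc_{n*}(y^2)+\frac{2(1-y)}{1-q}(m_0+\dots+m_{n-1}).
\]
Applying \eqref{Ktilde} once more, we get $\mathcal T'(1)=-2M/(1-q)$.

\emph{Dependence on $y$.} Let $w=qy+1/y$ and $Y=y^{-n}g_L(y)\Pi(y)U(y)$. Index the
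rows and columns of $Y$ by $0,1$, and put
\begin{align*}
\vartheta_1&=(1-q^2y^2)Y_{10}/y^2,&\vartheta_3&=(Y_{00}+qy^2Y_{11})/y^2,\\
\vartheta_2&=(1-q^2y^2)Y_{01}/y^2,&\vartheta_4&=(qY_{00}+Y_{11})/y.
\end{align*}
With no sites, these are
\begin{align*}
\vartheta_1&=\alpha\,(w^2-(1+q)^2),&\vartheta_3&=\kappa_Lw+(1+q)(\alpha-\gamma),\\
\vartheta_2&=\gamma\,(w^2-(1+q)^2),&\vartheta_4&=(\alpha-\gamma)w+(1+q)\kappa_L.
\end{align*}
Add a site with parameter $p$, and write $\bar p=1/p$. Multiplying out the
matrices displayed above, we find that the new values are
\begin{align*}
\vartheta_1'&=\vartheta_1\bigl[(w-\bar p-qp)E_\circ+(w-p-q\bar p)E_\bullet\bigr]\\
&\qquad+(1-q)\bigl[(w-(1+q)p)\vartheta_3+(pw-1-q)\vartheta_4\bigr]E_-,\\
\vartheta_2'&=q\vartheta_2\bigl[(w-p-q\bar p)E_\circ+(w-\bar p-qp)E_\bullet\bigr]\\
&\qquad+q(1-q)\bigl[(w-(1+q)\bar p)\vartheta_3+(\bar pw-1-q)\vartheta_4\bigr]E_+,\\
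\vartheta_3'&=\vartheta_3\bigl[(w-qp-q\bar p)E_\circ+q(w-p-\bar p)E_\bullet\bigr]\\
&\qquad+(1-q)\bigl[\vartheta_4(E_\bullet-qE_\circ)+p\vartheta_2E_-+\bar p\vartheta_1E_+\bigr],\\
\vartheta_4'&=\vartheta_4\bigl[q(w-p-\bar p)E_\circ+(w-qp-q\bar p)E_\bullet\bigr]\\
&\qquad+(1-q)\bigl[\vartheta_3(E_\circ-qE_\bullet)+\vartheta_2E_-+\vartheta_1E_+\bigr].
\end{align*}
By induction, $\vartheta_1$ and $\vartheta_2$ are polynomials in $w$ with leading
terms $\alpha w^{n+2}$ and $\gamma q^nw^{n+2}$, while $\vartheta_3$ and
$\vartheta_4$ are polynomials in $w$ of degree at most $n+1$. Put
\[
h(y)=\frac{(1-q^2y^2)\,g(y)\,\Pi(y)}{(1-qy^2)\,y^{n+2}}.
\]
Then
\[
h(y)\mathcal T(y)=\beta\omega\,\vartheta_1+\frac{\delta}{q\omega}\,\vartheta_2
+(\beta-\delta)\vartheta_3+\kappa_R\vartheta_4
\]
is a polynomial in $w$ with leading term
$(\alpha\beta\omega+\gamma\delta q^{n-1}/\omega)w^{n+2}$.

The function $h(y)+h(1/(qy))$ is invariant under $y\mapsto1/(qy)$, so it cannot
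have simple poles at the fixed points $qy^2=1$. It is therefore also a polynomial
in $w$, and its leading term is $(\alpha\beta+\gamma\delta q^{n-1})w^{n+2}$. The
difference of our two polynomials has leading coefficient $\lambda_n$. It vanishes
at $y=\pm1$, because $\mathcal T(\pm1)=1$ and $h(\pm1/q)=0$. So it is divisible by
\[
w^2-(1+q)^2=(1-y^2)(1-q^2y^2)/y^2 .
\]
Expand the quotient in powers of $v=(w-1-q)/(1-q)^2$. This gives matrices $\hl_k$
with
\[
\mathcal T(y)=\Lambda(y;\hl)+\frac{h(1/(qy))}{h(y)} .
\]
The last term vanishes at $y=y_j^{\pm1}$, which proves the first assertion. When
$\by=\one$ it vanishes to order $2n+1$ at $y=1$. In that case
$\mathcal T'(1)=\Lambda'(1;\hl)=-2\hl_0/(1-q)$, so $\hl_0=M$.
\end{proof}

For $\by$ near $\one$, let $\mathcal P$ be the left side of \eqref{Pdef}, regarded
as a function of $X$, and let $X_j$ be the value of $X$ at $y_j$. Define
$P_0,\dots,P_{n-1}$ to be the coefficients of the remainder of $\mathcal P$ modulo
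$\prod_j(X-X_j)$. They are holomorphic in $\by$, and at $\by=\one$ they agree with
Definition \ref{quadrics}.

\begin{corollary}\label{generic}
For generic parameters and generic $\by$, the matrices $\hl_k$ commute and have
$2^n$ distinct joint eigenvalues. Each of these solves $P_0=\dots=P_{n-1}=0$.
\end{corollary}

\begin{proof}
By interpolation at the points $y_j$, each $\hl_k$ is a linear combination of
$1,S_1,\dots,S_n$. The $S_j$ are rational in all the parameters. At $q=1$ every
$\Rc_i$ is the exchange of two factors, so $S_j$ acts on site $j$ alone, as
$K_L(y_j)K_R(y_j)$. This $2\times2$ matrix generically has distinct eigenvalues:
at $\omega=1$ they are $1$ and $y_j^4g(1/y_j)/g(y_j)$. Thus the $S_j$ have simple
joint spectrum at some point, and hence generically. A joint eigenvalue satisfies
$\Lambda(y_j)\Lambda(1/y_j)=1$ for all $j$, which says that $\mathcal P$ vanishes
at every $X_j$.
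\end{proof}

\section{Explicit formulae for the eigenvectors and their norms}\label{sec:vec}

The vectors of Definition \ref{RL} satisfy $\bra{\ell}m_i=0$ and $m_i\ket{r}=0$
for $1\le i<n$. They also satisfy $\bra{\ell}m_n=-(\beta+\delta)\bra{\ell}$ and
$m_n\ket{r}=0$. So both are fixed by every $\Rc_i$, and
\begin{equation}\label{Keig}
\bra{\ell}K_R(y)=\frac{y^2g_R(1/y)}{g_R(y)}\bra{\ell},\qquad K_R(y)\ket{r}=\ket{r}.
\end{equation}
Let
\[
\mu(\bz)=\prod_{j=1}^n\frac{g_L(z_j)}{1-z_j^2}\prod_{i<j}\frac{1-qz_iz_j}{1-z_iz_j},
\]
and write $\bz^{-1}=(1/z_1,\dots,1/z_n)$. The next lemma supplies our dual bases.

\begin{lemma}\label{orth}
Let $\bz\in W\by$. If $\bz$ is a rearrangement of $\by^{-1}$, then
$\bra{\ell}\Rc(\bz\leftarrow\by)\ket{r}=c_n/\mu(\bz)$. Otherwise
$\bra{\ell}\Rc(\bz\leftarrow\by)\ket{r}=0$.
\end{lemma}

\begin{proof}
Permuting $\by$ or $\bz$ does not change the matrix element. If only $k<n$
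coordinates are inverted, we may therefore use moves which involve only the first
$k$ sites. The last site then contributes the factor
$(-\delta/\omega)\beta+\beta(\delta/\omega)=0$.

The same argument applies to the standard basis $\mathsf T_w$, $w\in W$, of the
Hecke algebra generated by $m_0,\dots,m_{n-1}$. Indeed, $w$ factors with additive
lengths as $w'w_kw''$, where $w',w''\in\sn$ and $w_k$ involves only
$s_0,\dots,s_{k-1}$. Here $k$ is the number of coordinates which $w$ inverts, and
$w_k$ has length $\binom{k+1}2$. It follows that
\begin{equation}\label{short}
\bra{\ell}m_{i_1}\cdots m_{i_p}\ket{r}=0\qquad
\text{if } p<\tbinom{n+1}2 \text{ and } 0\le i_1,\dots,i_p<n .
\end{equation}

To invert every coordinate, follow the labels of the staircase in order. This uses
one factor $K_L(z_j)$ for each $j$, and one factor $\Rc(z_iz_j)$ for each $i<j$.
Expand the product. By \eqref{short} only the longest term survives, and it equals
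$\bra{\ell}m_T\ket{r}/\mu(\bz)$ with $T$ the whole staircase.

It remains to show that $\bra{\ell}m_T\ket{r}=c_n$. By \eqref{short} we may add a
scalar to each factor of $m_T$. Let $e=\ket{\bullet}-\ket{\circ}$. For
$f=f_0\ket{\circ}+f_1\ket{\bullet}$ we have
\[
m_0f=(\alpha f_0-\gamma f_1)\,e,\qquad
(m_i+\kappa)(e\otimes f)=\kappa\,f\otimes e,\quad
\text{where }\kappa=\frac{f_0+qf_1}{f_0+f_1}.
\]
So the first row of the staircase replaces the first factor of $\ket{r}$ by $e$,
and then carries $e$ to site $n$. The constants $\kappa$ telescope, and the total
scalar is
\[
(\alpha\beta-\gamma\delta q^{n-1}/\omega)\,
\frac{\beta+\delta q^{n-1}/\omega}{\beta+\delta/\omega}.
\]
Pairing $e$ with the last factor of $\bra{\ell}$ gives $\beta+\delta/\omega$. The
other sites now carry the vector $\ket{r}$ for $n-1$ sites, and we finish by
induction.
\end{proof}

In what follows $\sum_\bz$ runs over the $2^n$ points with $z_j\in\{y_j,1/y_j\}$.
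Put
\[
\Phi(\bz)=\prod_{j=1}^n\frac{g_R(z_j)\,u(z_j)}{(1-q)z_j},
\]
and define
\begin{align}
R(\by)&=\sum_\bz\mu(\bz)\,\Phi(\bz)\;\Rc(\by\leftarrow\bz^{-1})\ket{r},\label{Rsum}\\
L(\by)&=\sum_\bz\mu(\bz)\prod_{j=1}^nu(z_j)\;\bra{\ell}\Rc(\bz\leftarrow\by).\label{Lsum}
\end{align}
These also depend on $\lambda$, through $u$. By Lemma \ref{orth}, the row vectors
$\bra{\ell}\Rc(\bz\leftarrow\by)$ and the column vectors
$\Rc(\by\leftarrow\bz^{-1})\ket{r}$ are dual bases, up to the factors
$c_n/\mu(\bz)$. In particular, for $\bz\in W\by$,
\begin{equation}\label{coords}
\bra{\ell}\Rc(\bz\leftarrow\by)\,R(\by)=c_n\Phi(\bz),\qquad
L(\by)\,\Rc(\by\leftarrow\bz)\ket{r}=c_n\prod_{j=1}^nu(1/z_j).
\end{equation}

\begin{lemma}\label{regular}
The vectors $R(\by)$ and $L(\by)$ are holomorphic near $\by=\one$, jointly with
$\lambda$ and the parameters. Their values at $\by=\one$ are the vectors
$R(\lambda)$ and $L(\lambda)$ of Definition \ref{RL}.
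\end{lemma}

\begin{proof}
By Proposition \ref{cocycle}, $W$ acts on row vector valued functions by
\[
(s_i\cdot F)(\by)=F(s_i\by)\,\Rc(s_i\by\leftarrow\by).
\]
This action is semilinear over scalar functions. Let
$\pi_iF=(F-\theta_i\,s_i\cdot F)/(1-\theta_i)$. From the definitions of $\Rc_i$
and $K_L$ we get
\[
\pi_iF=A_iF+(B_iF)\,m_i .
\]

The $\theta_i$ are the exponentials of the simple roots of type $C_n$. Demazure's
formula \cite{Dem} states that the product of the $\pi_i$ along a reduced word for
the longest element of $W$ is
\[
F\longmapsto\sum_{w\in W}w\cdot\Bigl(F\Big/\prod_\theta(1-\theta)\Bigr),
\]
where $\theta$ runs over the exponentials of the positive roots. This is an
identity in the twisted group algebra of $W$, so it applies to our action.

Suppose that $F$ is $\sn$-invariant. Then $\pi_iF=F$ for $i\geq1$. The labels of
the staircase form a reduced word for the minimal representative of the longest
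coset in $W/\sn$. So applying the $\pi_i$ along the staircase gives
\[
\sum_{w\in W/\sn}w\cdot\Biggl(\frac{F}{\prod_j(1-y_j^2)\prod_{i<j}(1-y_iy_j)}\Biggr).
\]
For $F=\prod_jg_L(y_j)u(y_j)\prod_{i<j}(1-qy_iy_j)\bra{\ell}$ this is
\eqref{Lsum}. The dependence of the function $u$ on $\by$ through $\Pi$ is
$W$-invariant, so it is not affected by the operators. The $A_i$ and $B_i$
preserve holomorphy near $\one$, and expanding the product of the $\pi_i$ gives
the sum over $T$ in Definition \ref{RL}.

For column vectors use the action
$(s_i\cdot F)(\by)=\Rc(\by^{-1}\leftarrow s_i\by^{-1})F(s_i\by)$. Then
$\pi_iF=A_iF+m_iB_iF$. The same argument, with $\ket{r}$ in place of $\bra{\ell}$
and $g(y)u(y)/((1-q)y)$ in place of $g_L(y)u(y)$, produces $R(\by^{-1})$.
\end{proof}

Let $J$ denote the Jacobian of the deformed polynomials $P_0,\dots,P_{n-1}$. The
following identity is what makes the spectral sum a residue.

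\begin{proposition}\label{norm}
Let $\lambda$ be a joint eigenvalue as in Corollary \ref{generic}, and suppose
that $u(y_j^{\pm1})\neq0$ for all $j$. Then $R(\by)$ and $L(\by)$ are the
corresponding right and left eigenvectors, and
\[
L(\by)R(\by)=c_n\,J(\lambda)\,\frac{\prod_ju(y_j)u(1/y_j)}{I(\by)},
\]
where
\[
I(\by)=\prod_{j=1}^n\frac{(1-q)^{2n+2}}{g(y_j)g(1/y_j)}\;
\prod_{i<j}\ \prod_{\epsilon,\epsilon'=\pm1}\frac{1}{1-qy_i^{\epsilon}y_j^{\epsilon'}} .
\]
Moreover $I(\one)=1$.
\end{proposition}

\begin{proof}
For $z=y_j^{\pm1}$ we have $\Lambda(z)\Lambda(1/z)=1$, and therefore
\begin{equation}\label{uLambda}
u(z)=\Lambda(z)\,u(1/z).
\end{equation}

Let $\psi$ be the right eigenvector, and let
$\psi_\bz=\bra{\ell}\Rc(\bz\leftarrow\by)\psi$. This is symmetric in the
coordinates of $\bz$. By \eqref{Sj} and Proposition \ref{transfer},
\[
K_R(z_n)\,\Rc(\bz\leftarrow\by)\,\psi=\Lambda(z_n)\,\Rc(s_n\bz\leftarrow\by)\,\psi .
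\]
Applying $\bra{\ell}$ and using \eqref{Keig}, we obtain
\[
\frac{z_n^2\,g_R(1/z_n)}{g_R(z_n)}\,\psi_\bz=\Lambda(z_n)\,\psi_{s_n\bz}.
\]
These relations determine the $\psi_\bz$ up to a common factor, and by
\eqref{uLambda} the numbers $\Phi(\bz)$ satisfy them. So $\psi$ is proportional to
$R(\by)$, by \eqref{coords}.

Similarly, if $\chi$ is the left eigenvector and
$\chi_\bz=\chi\,\Rc(\by\leftarrow\bz)\ket{r}$, then
$\chi_{s_n\bz}=\Lambda(z_n)\chi_\bz$. The numbers $\prod_ju(1/z_j)$ satisfy this
relation, so $\chi$ is proportional to $L(\by)$.

Now \eqref{Lsum}, \eqref{coords} and \eqref{uLambda} give
\begin{equation}\label{Sigma}
L(\by)R(\by)=c_n\,\Sigma\,\prod_{j=1}^nu(y_j)u(1/y_j),\qquad
\Sigma=\sum_\bz\mu(\bz)\prod_{j=1}^n\frac{g_R(z_j)\Lambda(z_j)}{(1-q)z_j}.
\end{equation}
We must show that $J=I(\by)\Sigma$. By the definition of the $P_k$,
\[
J=\det\Bigl(\frac{\partial\mathcal P(X_j)}{\partial\lambda_l}\Bigr)\Big/\prod_{i<j}(X_j-X_i),
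\]
and
\[
\frac{\partial\mathcal P(X_j)}{\partial\lambda_l}
=\sum_{z=y_j^{\pm1}}
\frac{(1-q)^{2n+2}\,\Lambda(z)\,(1-q/z^2)\,z^{-n}}{(1-z^2)\,g(1/z)\,\Pi(1/z)}\;v(1/z)^l .
\]
Expand the determinant by linearity in its rows. We get a sum over $\bz$ of
Vandermonde determinants in the $v(1/z_j)$. We have
\[
\frac{v(1/z_j)-v(1/z_i)}{X_j-X_i}=\frac{z_iz_j\,(1-q/(z_iz_j))}{1-z_iz_j}
\]
and
\[
\prod_j\Pi(1/z_j)=\prod_j(1-q)\Bigl(1-\frac q{z_j^2}\Bigr)
\prod_{i<j}\Bigl(1-\frac q{z_iz_j}\Bigr)^2\Bigl(1-\frac{qz_i}{z_j}\Bigr)\Bigl(1-\frac{qz_j}{z_i}\Bigr).
\]
Since $\prod_{i<j}z_iz_j=\prod_jz_j^{n-1}$, the term indexed by $\bz$ equals
\[
I(\by)\prod_j\frac{g(z_j)\Lambda(z_j)}{(1-q)z_j(1-z_j^2)}\prod_{i<j}\frac{1-qz_iz_j}{1-z_iz_j}.
\]
This is $I(\by)$ times the corresponding term of $\Sigma$.

Finally $g(1)=(1-q)^2$, so the exponent of $1-q$ in $I(\one)$ is
$n(2n+2)-4n-2n(n-1)=0$.
\end{proof}

\section{The contour integral}\label{sec:int}

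We use the multidimensional Rouch\'e principle for zeros and for residues, in the
following special case.

\begin{theorem}\cite{AY,Tsi}\label{rouche}
Let $\Delta=\{|\lambda_k|\le r_k,\ 0\le k<n\}$, and let $P_0,\dots,P_{n-1}$ be
polynomials with $|P_k-\lambda_k^2|<r_k^2$ on $\Delta$. Then they have exactly
$2^n$ common zeros in $\Delta$, counted with multiplicity. These zeros lie in the
interior and depend continuously on the $P_k$. If $G$ is holomorphic near
$\Delta$, then
\[
\oint_{|\lambda_k|=r_k}\frac{G(\lambda)}{P_0\cdots P_{n-1}}\prod_k\frac{d\lambda_k}{2\pi i}
\]
is the sum of the local residues at these zeros. The local residue at a simple
zero is the value of $G$ divided by the Jacobian.
\end{theorem}

\begin{lemma}\label{dominant}
The polynomials of Definition \ref{quadrics} satisfy the hypothesis of Theorem
\ref{rouche} with $r_k=\varrho^{2-2^{-k}}$, for all sufficiently large $\varrho$.
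This holds locally uniformly in the parameters, for $q\neq1$ and $\omega\neq0$.
\end{lemma}

\begin{proof}
The part of \eqref{Pdef} which is homogeneous of degree two in
$\lambda_0,\dots,\lambda_{n-1}$ is
\[
(1+O(X))\sum_{i,j<n}\lambda_i\lambda_j\,v(y)^iv(1/y)^j .
\]
Here $v(y)$ and $v(1/y)$ have simple zeros at $y=1$, and
$v(y)v(1/y)=X+O(X^2)$. Hence $P_k-\lambda_k^2$ consists of terms of degree at most
one, together with terms $\lambda_i\lambda_j$ for which $i+j\le2k$ and
$(i,j)\neq(k,k)$.

The sequence $2-2^{-k}$ is increasing and strictly concave, so $r_ir_j=o(r_k^2)$
for each such pair. It takes values in $[1,2)$, so also $r_i=o(r_k^2)$ for all $i$
and $k$.
\end{proof}

As $\varrho$ grows, these polydiscs exhaust $\C^n$. So the system has exactly
$2^n$ solutions, and the integral in \eqref{mainformula} does not depend on
$\varrho$ once $\varrho$ is large. We are now ready to prove the main theorem.

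\begin{proof}[Proof of Theorem \ref{main}]
Both sides are continuous in the parameters, so we may assume that
$\alpha,\beta,\gamma,\delta,q,\omega$ are generic. Choose $\varrho$ as in Lemma
\ref{dominant}, and so large that the eigenvalues of $\hl_k$ at $\by=\one$ have
modulus less than $r_k$.

Now move the parameters slightly, and move $\by$ slightly away from $\one$, to a
point at which Corollary \ref{generic} applies. The hypothesis of Theorem
\ref{rouche} still holds, and the $2^n$ distinct joint eigenvalues still lie in
$\Delta$. They are therefore all the zeros in $\Delta$, and these zeros are simple.
Since $u(1)=1$ for every $\lambda$, the numbers $u(y_j^{\pm1})$ are close to $1$
uniformly on $\Delta$.

By the spectral decomposition, Proposition \ref{norm} and Theorem \ref{rouche},
\begin{align*}
F(\hl_0)&=\sum_\lambda F(\lambda_0)\,\frac{R(\by)L(\by)}{L(\by)R(\by)}\\
&=\frac{I(\by)}{c_n}\oint\cdots\oint
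\frac{F(\lambda_0)\,R(\by)L(\by)}{\prod_ju(y_j)u(1/y_j)\ P_0\cdots P_{n-1}}
\prod_k\frac{d\lambda_k}{2\pi i}.
\end{align*}
Let the parameters return to their original values, and let $\by\to\one$. The left
side tends to $F(M)$ by Proposition \ref{transfer}. By Lemma \ref{regular} the
integrand converges uniformly on the contours. Since $I(\one)=1$, the limit is the
asserted formula.
\end{proof}

\begin{proof}[Proof of Corollary \ref{spectrum}]
The algebra $\mathcal A=\C[\lambda]/(P_0,\dots,P_{n-1})$ has dimension $2^n$. The
sum of the local residues vanishes on the ideal $(P_0,\dots,P_{n-1})$, so it is a
linear form on $\mathcal A$.

Theorem \ref{main} with $F=1$ says that the $R_\tau$ and the $L_\sigma/c_n$ are
biorthogonal for this form. They are therefore dual bases of $\mathcal A$. Taking
$F(\lambda_0)=\lambda_0$ gives $MR=\lambda_0R$ and $LM=\lambda_0L$ in
$\mathcal A$. This proves the statements about the basis and the eigenvalues.

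Evaluating these two identities at a solution gives eigenvectors. They are nonzero,
because \eqref{coords} at $\by=\one$ reads
\begin{equation}\label{normalization}
\bra{\ell}R(\lambda)=c_n,\qquad L(\lambda)\ket{r}=c_n .
\end{equation}
Finally, by Theorem \ref{rouche} every solution is a limit of solutions for
generic parameters and generic $\by$. So $LR=c_nJ$ follows from Proposition
\ref{norm}.
\end{proof}

\section{Specializations}\label{sec:special}

Let $\bra{\Omega}=(1,1)^{\otimes n}$ be the row vector which sums over all states.
We first compute the sum of the entries of $R$.

\begin{lemma}\label{sumR}
For all $\lambda$ we have
$\bra{\Omega}R(\lambda)=D(\lambda)\prod_{i=0}^{n-1}(\beta+\delta q^i/\omega)$.
\end{lemma}

\begin{proof}
We have $\bra{\Omega}m_i=0$ for $0\le i<n$. So \eqref{Rsum} gives
\[
\bra{\Omega}R(\by)=\langle\Omega|r\rangle\sum_\bz\mu(\bz)\Phi(\bz),
\]
and $\langle\Omega|r\rangle$ is the stated product. Since
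\[
\frac{1-qz_iz_j}{1-z_iz_j}=\frac{v(z_i)-v(z_j)}{X_j-X_i},
\]
the sum over $\bz$ equals
\[
\det_{j,l}\Biggl(\sum_{z=y_j^{\pm1}}\frac{g(z)u(z)(-v(z))^l}{(1-q)z(1-z^2)}\Biggr)
\Big/\prod_{i<j}(X_j-X_i).
\]
As $\by\to\one$ this tends to \eqref{Ddef}.
\end{proof}

\subsection{The steady state and staircase tableaux}

\begin{proof}[Proof of Corollary \ref{stationary}]
The formulae are identities between rational functions, so we may assume that the
rates are positive and $c_n\neq0$. When $\omega=1$ we have $\lambda_n=0$. So at
$\lambda=0$ we have $\Lambda=u=1$, and every $P_k$ vanishes.

By Corollary \ref{spectrum}, $R(0)$ lies in the kernel of $M$. By Theorem
\ref{CWthm} it is therefore proportional to the vector $Z=(Z_\tau)$. Apply the
second part of Theorem \ref{CWthm} to the last letter $n$ times. This gives
\[
\bra{\ell}Z=\prod_{i=0}^{n-1}(\alpha\beta-\gamma\delta q^i).
\]
Comparing with \eqref{normalization} proves the formula for $Z_\tau$, and Lemma
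\ref{sumR} then gives $Z_n=D(0)$.

In the same way $L(0)$ is proportional to $\bra{\Omega}$, and
\eqref{normalization} gives $L(0)=c_n\bra{\Omega}/\langle\Omega|r\rangle$. Hence
$c_nJ(0)=L(0)R(0)=c_nZ_n$. The origin is thus a simple zero, and the residue there
is $R_\tau(0)L_\sigma(0)/(c_nJ(0))=Z_\tau/Z_n$.
\end{proof}

\begin{remark}
By \cite{CSSW}, $Z_n$ is $(abcd;q)_n(\alpha\beta/(1-q))^n$ times the mean of
$(2+2x)^n$ for the Askey-Wilson weight. So Corollary \ref{stationary} identifies
these shifted moments with the Jacobian of the equations for the spectrum. It also
gives one answer to the request in \cite[Section 5]{CSSW} for a formula for
$Z_\tau$ with all parameters general, although our sum has signs.
\end{remark}

\subsection{The current at finite time}

\begin{proof}[Proof of Corollary \ref{current}]
The initial law is $\ket{r}/\langle\Omega|r\rangle$, so the expectation equals
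$\bra{\Omega}e^{tM}\ket{r}/\langle\Omega|r\rangle$. If $c_n\neq0$, apply Theorem
\ref{main}, then \eqref{normalization} and Lemma \ref{sumR}. The resulting formula
does not involve $c_n$, so it extends by continuity.

The numbers $\alpha\beta$ and $\gamma\delta$ are the coefficients of $y^0$ and
$y^4$ in $g$. Thus $\lambda_n$, $\Lambda$, the $P_k$ and $D$ all depend on the
boundary rates only through $g$. When $\delta=0$ the initial state is empty for
every $\omega>0$, and the generating function determines the law of $J_t$.
\end{proof}

\subsection{Small examples}

\begin{example}
Let $n=1$, so that $Z_1=\alpha+\beta+\gamma+\delta$. Definition \ref{quadrics}
gives
\[
P_0=\lambda_0^2+Z_1\lambda_0-(\omega-1)(\alpha\beta-\gamma\delta/\omega),
\]
which is the characteristic polynomial of $M$. The staircase has one box, and
\[
R=(\lambda_0+Z_1+M)\ket{r},\qquad L=\bra{\ell}(\lambda_0+Z_1+M),\qquad
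D=\lambda_0+Z_1 .
\]
Modulo $P_0$, the matrix $RL/c_1$ is the adjugate of $\lambda_0-M$. So Theorem
\ref{main} reduces to Cauchy's formula for $e^{tM}$.
\end{example}

\begin{example}
Let $n=2$, $\alpha=\beta=1$ and $q=\gamma=\delta=0$. Then
\begin{align*}
P_0&=\lambda_0^2+3\lambda_0-\lambda_1,\\
P_1&=\lambda_1^2-\lambda_0\lambda_1-4\lambda_0+3\lambda_1-2(\omega-1)(1+\lambda_0).
\end{align*}
Eliminating $\lambda_1$ gives $(\lambda_0+1)^3(\lambda_0+2)-2\omega(\lambda_0+1)$,
which is the characteristic polynomial of $M$. Definition \ref{RL} gives
$R_{\bullet\bullet}=1$ and $R_{\circ\bullet}=1+\lambda_0$, in agreement with the
$\bullet\bullet$ entry of $MR=\lambda_0R$. At $\omega=1$ we find
\[
J(0)=\det\begin{pmatrix}3&-1\\-4&3\end{pmatrix}=5,\qquad
D(0)=\det\begin{pmatrix}2&-1\\-1&3\end{pmatrix}=5,
\]
and this is the Catalan number $Z_2$.
\end{example}

\section{Open problems}

We end with some questions which the formula raises.

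\begin{problem}
Analyze the integral in Corollary \ref{current} as $n\to\infty$, with $t$ of order
$n^{3/2}$ and $|a|,|b|,|c|,|d|<1$.
\end{problem}

\begin{problem}
By Corollary \ref{stationary}, the constant term of $R_\tau(\lambda)$ at
$\omega=1$ counts staircase tableaux, up to a simple factor. Interpret the other
coefficients of $R_\tau$ and $L_\sigma$ in terms of tableaux.
\end{problem}

\begin{problem}
Explain the symmetry in Corollary \ref{current} by a coupling or a bijection.
\end{problem}

\begin{problem}
Take the limit $n\to\infty$ in Theorem \ref{main} at fixed $t$, and compare the
result with the half-line formulae of \cite{GGMW,GGGMW}.
\end{problem}

\begin{problem}
Extend Theorem \ref{main} to the two-species ASEP, so that the residue at the
origin counts rhombic staircase tableaux \cite{CMW}.
\end{problem}

\end{document}
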